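\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\LO}{\mathrm{LO}}

\title{Aldous--Hoover representations over Ramsey structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Aldous--Hoover theorem was extended by Ackerman and by Crane--Towsner to invariant random expansions of structures with disjoint $n$-amalgamation for every $n$. We show that higher amalgamation can be replaced by the Ramsey property. Let $\M$ be $\omega$-categorical, not highly algebraic, and with weak elimination of imaginaries. Then every invariant random expansion of $\M$ has an Aldous--Hoover representation over any Ramsey expansion of $\M$. This classifies the invariant and the quasi--invariant random expansions of all free amalgamation structures in finite relational languages, including the Henson graphs and the generic tetrahedron-free hypergraph. It also gives a positive answer, for the groups $\Aut(\M)$ above, to the unique ergodicity question of Angel--Kechris--Lyons.
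\end{abstract}

\maketitle

\section{Introduction}

By the theorem of Aldous \cite{Ald} and Hoover \cite{Hoo}, a random countable structure whose law is invariant under all permutations can be sampled from independent uniform variables attached to the finite subsets of its domain. A basic problem in exchangeability theory is to find the corresponding description when the domain already carries a structure $\M$, and invariance is required only under $\Aut(\M)$.

Let $\M$ be a countably infinite structure with domain $M$ and set $G:=\Aut(\M)$. All tuples in this paper are finite, possibly empty, and without repetitions. An {\bf array} on $\M$ is a family $\xi=(\xi_{\bar a})$ of $[0,1]$-valued random variables indexed by the tuples in $M$. It is {\bf invariant} if $(\xi_{g\bar a})$ has the same law as $\xi$ for all $g\in G$. A random expansion of $\M$ by countably many relations is an array in which $\xi_{\bar a}$ codes the structure induced on $\bar a$. Throughout, $u=(u_A)$ is a family of independent uniform variables in $[0,1]$ indexed by the finite sets $A\subseteq M$, and for $\bar a=(a_0,\ldots,a_{n-1})$ we set
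\[u[\bar a]:=\big(u_{\{a_i\colon i\in I\}}\big)_{I\subseteq\{0,\ldots,n-1\}}.\]

\begin{definition}
An array is {\bf representable over} an expansion $\M^*$ of $\M$ if it has the same law as $\big(f_{p(\bar a)}(u[\bar a])\big)_{\bar a}$, where $p(\bar a)$ is the $\Aut(\M^*)$-orbit of $\bar a$ and the $f_p$ are Borel functions.
\end{definition}

Arrays which are representable over $\M$ itself are invariant. The converse was proved by Kallenberg \cite{Kal} for $(\mathbb{Q},<)$, and by Ackerman \cite{Ack} and Crane and Towsner \cite{CT} for homogeneous structures with disjoint $n$-amalgamation for all $n$. That hypothesis already fails for the generic triangle-free graph, and the problem of going beyond it is discussed in \cite{CT,BJM}. Jahel and Tsankov \cite{JT} described the \emph{unary} invariant arrays under general model theoretic assumptions. Braunfeld, Jahel and Marimon \cite{BJM} showed that, for many hypergraphs, invariant random expansions of \emph{lower arity} are exchangeable. To our knowledge, arbitrary invariant arrays had not been classified even on the triangle-free graph, and a classification under a general hypothesis on $G$ is described in \cite{Ts24} as out of reach for the moment.

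We obtain such a classification when there is little algebraicity. For finite $A\subseteq M$, let $G_A$ be the pointwise stabilizer of $A$ and let $\acl(A)$ be the union of the finite $G_A$-orbits in $M$. We say that $\M$ has {\bf no algebraicity} if $\acl(A)=A$ for all $A$. Following Conley, Jahel and Panagiotopoulos \cite{CJP}, $\M$ is {\bf not highly algebraic} if there is a finite $F$ with $\acl(A)\subseteq A\cup F$ for all $A$. It has {\bf weak elimination of imaginaries} if every open subgroup of $G$ contains some $G_A$ with finite index.

\begin{definition}
We call $\M$ {\bf admissible} if it is $\omega$-categorical, is not highly algebraic, and has weak elimination of imaginaries.
\end{definition}

A structure is {\bf Ramsey} if its automorphism group is extremely amenable; see \cite{KPT}. We call $\M$ {\bf order--Ramsey} if it is Ramsey, or becomes Ramsey after adding a free linear order; see Section \ref{SS:flows}. By the Ne\v{s}et\v{r}il--R\"odl theorem \cite{NR}, every Fra\"iss\'e limit with free amalgamation in a finite relational language is order--Ramsey. Our main result is the following.

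\begin{theorem}\label{T:main}
Let $\M$ be admissible.
\begin{enumerate}
\item Every invariant array on $\M$ is representable over every Ramsey expansion of $\M$.
\item If $\M$ is order--Ramsey, then an array on $\M$ is invariant if and only if it is representable over $\M$.
\end{enumerate}
\end{theorem}

In \cite{CJP}, quasi--invariant measures are built by averaging the translates of a measure which is invariant under the stabilizer of a tuple. Together with \cite{Ts24}, our proof shows that all quasi--invariant arrays arise in this way from representable ones.

\begin{corollary}\label{C:quasi}
Let $\M$ be admissible and order--Ramsey. The law of an array on $\M$ is $G$-quasi--invariant if and only if it is equivalent to a convex combination, with positive weights, of all the $G$-translates of countably many laws $\mu_i$, where each $\mu_i$ is representable over an expansion $(\M,\bar c_i)$ by finitely many constants.
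\end{corollary}

A Polish group is {\bf uniquely ergodic} if each of its minimal flows carries exactly one invariant probability measure. Angel, Kechris and Lyons \cite{AKL} asked whether this holds for every amenable Polish group with metrizable universal minimal flow. It was verified for many specific groups in \cite{AKL,PS}. For transitive admissible $\M$ it follows from \cite{JT}, provided that the universal minimal flow is known to be the space of linear orders. The representation lets us remove every assumption on the form of this flow.

\begin{theorem}\label{T:ue}
Let $\M$ be admissible. If $\Aut(\M)$ is amenable and has metrizable universal minimal flow, then it is uniquely ergodic.
\end{theorem}

Theorem \ref{T:ue} answers the question of \cite{AKL} for this class of groups only.

We use a reduction from \cite{CJP}. If $\M$ is not highly algebraic, then all of its algebraicity is removed by absorbing one finite set into the language, after which Neumann's lemma moves finite sets freely. Separately, a measure which depends on a marking of the domain can be made symmetric by integrating over all markings, with each finite pattern getting positive weight. We apply this averaging, which resembles the one in \cite{CJP}, to relatively independent self-joinings. We also borrow systems of models from Shelah \cite[Chapter XII]{Sh}, Skolem hulls from the Ehrenfeucht--Mostowski construction, and the coding of conditionally independent variables from \cite{Ald,Kal}. The products of random maps of minimal rank in Section \ref{S:ue} are familiar from road colouring and from coupling from the past.

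\subsection*{Outline and sketch of proofs}
Section \ref{S:back} recalls the results that we quote and draws some consequences of Neumann's lemma. Section \ref{S:trace} is the core of the paper. There we extend the conditional independence theorem of \cite{JT} from two $\sigma$-algebras to any number of them, provided that they come from a system of elementary substructures; the proof moves the witnesses of a correlation step by step into the smallest substructure. In Section \ref{S:rep} the Ramsey property supplies an equivariant system of this kind, which gives Theorem \ref{T:main} and Corollary \ref{C:quasi}. In Section \ref{S:ue} we view the representation of a measure on the universal minimal flow as a random self-map of that flow and deduce Theorem \ref{T:ue}. Section \ref{S:ex} contains examples.

\section{Background}\label{S:back}

\subsection{Flows and Ramsey structures}\label{SS:flows}
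A {\bf flow} is a continuous action on a nonempty compact Hausdorff space. A group is {\bf amenable} if all its flows have invariant probability measures, and {\bf extremely amenable} if they all have fixed points. The latter property passes to open subgroups \cite{BPT}. The {\bf universal minimal flow} is the minimal flow, unique up to isomorphism, which admits a continuous equivariant map into every flow. We write $\LO(M)$ for the flow of linear orders on $M$, $\tp(\bar a)$ for the $G$-orbit of $\bar a$, and $\{\bar a\}$ for its set of entries.

A linear order $<$ on $M$ is {\bf free} if:
\begin{enumerate}
\item[(a)] for every linear order $<'$ on a finite $A\subseteq M$, some $g\in G$ is increasing from $(A,<')$ to $(M,<)$;
\item[(b)] tuples with the same $G$-orbit and the same order type have the same $\Aut(\M,<)$-orbit.
\end{enumerate}
For a relational Fra\"iss\'e class with strong amalgamation, the limit of the class of all its linearly ordered members carries such an order.

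\subsection{Admissible structures}\label{SS:adm}
Let $\M$ be admissible. The set $K:=\bigcup_A(\acl(A)\setminus A)$ is finite and $G$-invariant, so $\acl(A)=A\cup K$ for all finite $A$. If $R$ is finite and an open subgroup of $G_R$ contains $G_A$ with finite index, then $G_A=G_{A\cup R}$. It follows that naming finitely many constants preserves admissibility. It also follows that, for finite $R\supseteq K$, the group $G_R$ acting on $M\setminus R$ is the automorphism group of an admissible structure with no algebraicity. This is the reduction used in \cite[Section 4]{CJP}.

We quote two results of Jahel and Tsankov. They rest on the classification of the unitary representations of oligomorphic groups \cite{Ts12}.

\begin{fact}[{\cite[Lemma 2.2 and Proposition 3.2]{JT}}]\label{F:diss}
Let $\M$ be admissible with no algebraicity. In a continuous unitary representation of $G$, let $p_A$ be the orthogonal projection onto the $G_A$-fixed vectors. Then $p_Ap_B=p_{A\cap B}$ for all finite $A,B\subseteq M$.
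\end{fact}

By the previous paragraph, the same holds for representations of $G_R$ and finite sets $A,B\supseteq R$.

\begin{fact}[{\cite[Theorem 1.2]{JT}}]\label{F:LO}
Let $\M$ be admissible with no algebraicity and let $G$ be transitive on $M$. Then $\LO(M)$ either has a fixed point, or its only invariant probability measure is the law of the uniform random order.
\end{fact}

\begin{lemma}\label{L:gen}
An $\omega$-categorical structure with no algebraicity is admissible if and only if $\langle G_A,G_B\rangle=G_{A\cap B}$ for all finite $A,B$.
\end{lemma}
\begin{proof}
If it is admissible, set $V:=\langle G_A,G_B\rangle$. By Fact \ref{F:diss}, the vector $\delta_V\in\ell^2(G/V)$ is fixed by $G_{A\cap B}$, so $V=G_{A\cap B}$. Conversely, let $V$ be an open subgroup and let $A$ be a minimal finite set with $G_A\leq V$. For $g\in V$ we have $G_{A\cap gA}\leq V$, so $gA=A$. Hence $[V:G_A]$ is finite.
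\end{proof}

\subsection{Moving finite sets}
Assume that $\M$ is admissible with no algebraicity. Neumann's lemma \cite[Lemma 2.3]{Neu} then says that if $C,F$ are finite and $\bar d$ is disjoint from $C$, some $h\in G_C$ makes $h\bar d$ disjoint from $F$.

A set $N\subseteq M$ is a {\bf model} if, for every finite $A\subseteq N$, it meets every $G_A$-orbit in $M$. By induction on length, it then contains a member of every $G_A$-orbit of tuples. An {\bf embedding} is a map $e\colon M\to M$ which agrees on each finite set with some element of $G$. Embeddings send models to models. A set is {\bf dense} if it meets every infinite $G_A$-orbit, for every finite $A\subseteq M$. Dense sets are models. A dense set remains dense when a finite set $F$ is removed, since every infinite $G_A$-orbit contains an infinite $G_{A\cup F}$-orbit.

\begin{lemma}\label{L:move}
The following hold.
\begin{enumerate}
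\item Let $C,F$ be finite and let $g\in G$ satisfy $gC\cap F=\emptyset$. There is an embedding $e$ which agrees with $g$ on $C$, so that $M\setminus e(M)$ is dense and contains $F$.
\item Let $B$ be finite, let $B_1,\ldots,B_k\subseteq B$ and set $P:=\bigcap_jB_j$. Let $\bar d,\bar d'$ be disjoint from $B$ and in the same $G_P$-orbit. Then they are joined by a finite sequence of tuples disjoint from $B$, in which any two consecutive tuples lie in the same $G_{B_j}$-orbit for some $j$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Define $e$ one point at a time, starting from $g\upharpoonright C$. Keep a finite set of forbidden values, initially $F$. There are infinitely many possible values for each new point, so we can avoid the forbidden ones. The groups $G_A$ have countably many infinite orbits in total, and after the $i$-th step we forbid an unused point of the $i$-th such orbit.

(2) Let $\bar d=g\bar d'$ with $g\in G_P$. By Lemma \ref{L:gen}, $g=g_1\cdots g_n$ with each $g_i$ in some $G_{B_j}$. Set $\gamma_i:=g_1\cdots g_i$ for $0\leq i\leq n$. Since $\bar d$ is disjoint from $B\cup gB$, there is $h\in G_{B\cup gB}$ with $h\bar d$ disjoint from $\bigcup_i\gamma_iB$. The tuples $\bar d_i:=\gamma_i^{-1}h\bar d$ are disjoint from $B$ and satisfy $\bar d_i=g_i^{-1}\bar d_{i-1}$. Finally, $\bar d_0\in G_B\bar d$ and $\bar d_n=g^{-1}hg\bar d'\in G_B\bar d'$.
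\end{proof}

\section{Systems of models are independent}\label{S:trace}

In this section $\M$ is admissible with no algebraicity, $\Omega$ is a metrizable $G$-flow, and $\mu$ is an invariant probability measure on $\Omega$. Functions are real valued, $\sigma$-algebras are taken modulo null sets, and $\|\cdot\|$ is the norm of $L^2(\mu)$. For finite $A$, let $\F_A$ be the $\sigma$-algebra of events fixed by $G_A$. For an arbitrary $N\subseteq M$ and a sequence $\bN=(N_1,\ldots,N_k)$ of subsets of $M$, set
\[\F_N:=\bigvee_{A\subseteq N\text{ finite}}\F_A\qquad\text{and}\qquad\F_{\bN}:=\F_{N_1}\vee\cdots\vee\F_{N_k}.\]
Note that $\F_{\bN}$ is usually much smaller than $\F_{N_1\cup\cdots\cup N_k}$. We call $\bN$ a {\bf $k$-system} if $\bigcap_{j\in J}N_j$ is a model for every nonempty $J\subseteq\{1,\ldots,k\}$. Its {\bf trace} on a set $B$ is $(N_j\cap B)_{j\leq k}$. The rest of the paper is built on the following statement.

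\begin{theorem}\label{T:trace}
Let $B\subseteq M$ be finite and let $f$ be bounded and $\F_B$-measurable. If two $k$-systems $\bN,\bN'$ have the same trace on $B$, then $\E[f\mid\F_{\bN}]=\E[f\mid\F_{\bN'}]$.
\end{theorem}

The proof is by induction on $k$. We first show that the inductive hypothesis allows us to change the position of one additional finite set relative to $B$.

\subsection{Changing an amalgam}

\begin{lemma}\label{L:amalgam}
Assume that Theorem \ref{T:trace} holds for $m$-systems. Let $B,D$ be finite, set $R:=B\cap D$, and let $\gamma\in G_R$ satisfy $B\cap\gamma D=R$. Let $\bN,\bN'$ be $m$-systems with
\[N_j\cap B=N'_j\cap B\quad\text{and}\quad\gamma(N_j\cap D)=N'_j\cap\gamma D\quad\text{for all }j\leq m.\]
Then, for every bounded $\F_B$-measurable $f$,
\[\big\|\E[f\mid\F_{\bN}\vee\F_D]\big\|=\big\|\E[f\mid\F_{\bN'}\vee\F_{\gamma D}]\big\|.\]
\end{lemma}
\begin{proof}
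We begin by comparing moments.

\begin{claim}\label{Cl:moments}
If $v_1,\ldots,v_n$ are bounded and $\F_B$-measurable, and $w_1,\ldots,w_n$ are bounded and $\F_D$-measurable, then
\begin{equation}\label{E:moments}
\E\prod_{s\leq n}\E[v_sw_s\mid\F_{\bN}]=\E\prod_{s\leq n}\E[v_s\cdot\gamma w_s\mid\F_{\bN'}].
\end{equation}
\end{claim}
\begin{proof}[Proof of Claim]
Let $\Lambda$ be the compact space of all sequences $\mathbf L=(L_1,\ldots,L_m)$ of subsets of $M$ which have the same trace on $R$ as $\bN$. Let $\lambda$ be the measure on $\Lambda$ which decides each statement $x\in L_j$, for $x\notin R$, by an independent fair coin. It is $G_R$-invariant. Almost surely $\bigcap_jL_j$ is dense, and so $\mathbf L$ is an $m$-system.

Let $\mu_{\mathbf L}$ be the $n$-fold relatively independent self-joining of $\mu$ over $\F_{\mathbf L}$. This is the measure on $\Omega^n$ with
\[\int\prod_{s}h_s(\omega_s)\,d\mu_{\mathbf L}=\E\prod_s\E[h_s\mid\F_{\mathbf L}]\]
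for all bounded $h_s$. Its marginals are $\mu$, and $g_*\mu_{\mathbf L}=\mu_{g\mathbf L}$. It depends measurably on $\mathbf L$, by martingale convergence along the traces of $\mathbf L$ on larger and larger finite sets. Hence
\[\rho:=\int\delta_{\mathbf L}\otimes\mu_{\mathbf L}\,d\lambda(\mathbf L)\]
is an invariant probability measure on the $G_R$-flow $\Lambda\times\Omega^n$, and $L^2(\rho)$ is a continuous representation of $G_R$.

For finite $C$, let $\chi_C(\mathbf L)$ be $1$ if $\mathbf L$ and $\bN$ have the same trace on $C$, and $0$ otherwise. Consider
\[\Phi:=\chi_B(\mathbf L)\prod_sv_s(\omega_s)\qquad\text{and}\qquad\Psi:=\chi_D(\mathbf L)\prod_sw_s(\omega_s).\]
The vectors $\Phi,\Psi,\gamma\Psi$ are fixed by $G_B,G_D,G_{\gamma D}$ respectively. By Fact \ref{F:diss} for $G_R$,
\[\langle\Phi,\Psi\rangle=\langle\Phi,p_R\Psi\rangle=\langle\Phi,p_R\gamma\Psi\rangle=\langle\Phi,\gamma\Psi\rangle.\]
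Only those $\mathbf L$ which have the same trace as $\bN$ on $B\cup D$ contribute to $\langle\Phi,\Psi\rangle$. For almost all of them, Theorem \ref{T:trace} for $m$-systems gives $\E[v_sw_s\mid\F_{\mathbf L}]=\E[v_sw_s\mid\F_{\bN}]$. So $\langle\Phi,\Psi\rangle$ is $2^{-m|(B\cup D)\setminus R|}$ times the left side of \eqref{E:moments}. Similarly, the $\mathbf L$ which contribute to $\langle\Phi,\gamma\Psi\rangle$ are those with the same trace as $\bN'$ on $B\cup\gamma D$. So $\langle\Phi,\gamma\Psi\rangle$ is the same positive constant times the right side of \eqref{E:moments}.
\end{proof}

For a finite partition $\mathcal Q\subseteq\F_D$ we have, with the convention $0/0=0$,
\[\big\|\E[f\mid\F_{\bN}\vee\mathcal Q]\big\|^2=\E\sum_{Q\in\mathcal Q}\frac{\E[f1_Q\mid\F_{\bN}]^2}{\E[1_Q\mid\F_{\bN}]}.\]
The conditional expectations on the right are bounded, so their joint law is determined by their mixed moments. By Claim \ref{Cl:moments}, these moments do not change when $\bN,\mathcal Q$ are replaced by $\bN',\gamma\mathcal Q$. The lemma follows by taking the supremum over $\mathcal Q$.
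\end{proof}

\subsection{Proof of Theorem \ref{T:trace}}

\begin{proof}[Proof of Theorem \ref{T:trace}]
For $k=1$, Fact \ref{F:diss} and martingale convergence give $\E[f\mid\F_N]=\E[f\mid\F_{N\cap B}]$. Let $k\geq2$ and assume the theorem for $k-1$.

Fix $B$, $f$ and $B_1,\ldots,B_k\subseteq B$. Call a $k$-system {\bf suitable} if its trace on $B$ is $(B_j)_{j\leq k}$, and write $\|f\|_{\bN}:=\|\E[f\mid\F_{\bN}]\|$. The largest suitable system is $\bN^+$, where $N_j^+:=B_j\cup(M\setminus B)$. Since $\F_{\bN}\subseteq\F_{\bN^+}$, it is enough to show that $\|f\|_{\bN}\geq\|f\|_{\bN^+}$ for every suitable $\bN$. For a tuple $\bar d$ disjoint from $B$, set
\[q(\bar d):=\inf\Big\{\|f\|_{\bN}\colon\bN\text{ is suitable and }\{\bar d\}\subseteq\bigcap_jN_j\Big\}.\]

\begin{claim}\label{Cl:step}
If $\bar d,\bar d'$ are disjoint from $B$ and lie in the same $G_{B_j}$-orbit for some $j$, then $q(\bar d)=q(\bar d')$.
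\end{claim}
\begin{proof}[Proof of Claim]
We may assume that $j=k$. Let $\bN'$ be suitable with $\{\bar d'\}\subseteq\bigcap_jN'_j$. By symmetry it suffices to show that $q(\bar d)\leq\|f\|_{\bN'}$.

By Lemma \ref{L:move}(1) there is an embedding $e$ which fixes $B_k$ pointwise and sends $\bar d'$ to $\bar d$, so that $e(M)\cap B=B_k$ and $Z:=M\setminus(e(M)\cup B)$ is dense. Define
\[N_k:=e(N'_k)\qquad\text{and}\qquad N_j:=e(N'_j)\cup B_j\cup Z\quad\text{for }j<k.\]
Since $e(N'_j)\cap B=B_j\cap B_k=B_j\cap e(M)$, for all $j\leq k$ we have
\[N_j\cap B=B_j\qquad\text{and}\qquad N_j\cap e(M)=e(N'_j).\]
An intersection of some of the $N_j$ is the $e$-image of a model if $N_k$ is among them, and contains $Z$ otherwise. So $\bN$ is a suitable $k$-system. All of its members contain $\{\bar d\}$, and hence $q(\bar d)\leq\|f\|_{\bN}$.

Let $D$ be finite with $B_k\subseteq D\subseteq N_k$, and let $\gamma\in G$ agree with $e^{-1}$ on $D$. Then $\gamma\in G_{B_k}$ and $\gamma D\subseteq N'_k$, so $B\cap D=B\cap\gamma D=B_k$. Moreover $\gamma(N_j\cap D)=N'_j\cap\gamma D$. Applying Lemma \ref{L:amalgam} to $(N_j)_{j<k}$ and $(N'_j)_{j<k}$, we get
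\[\Big\|\E\Big[f\Bigm|\bigvee_{j<k}\F_{N_j}\vee\F_D\Big]\Big\|=\Big\|\E\Big[f\Bigm|\bigvee_{j<k}\F_{N'_j}\vee\F_{\gamma D}\Big]\Big\|\leq\|f\|_{\bN'}.\]
As $D$ increases to $N_k$, the left side tends to $\|f\|_{\bN}$.
\end{proof}

Now let $\bN$ be suitable and let $\bar d$ be disjoint from $B$. The model $\bigcap_jN_j$ meets $B$ exactly in $P:=\bigcap_jB_j$. So it contains a tuple $\bar d'\in G_P\bar d$, and this tuple is disjoint from $B$. By Lemma \ref{L:move}(2) and Claim \ref{Cl:step},
\[\|f\|_{\bN}\geq q(\bar d')=q(\bar d)\geq\Big\|\E\Big[f\Bigm|\bigvee_{j\leq k}\F_{B_j\cup\{\bar d\}}\Big]\Big\|.\]
Letting $\{\bar d\}$ increase to $M\setminus B$ gives $\|f\|_{\bN}\geq\|f\|_{\bN^+}$.
\end{proof}

\section{Invariant arrays are representable}\label{S:rep}

Let $\M$ and $(\Omega,\mu)$ be as in Section \ref{S:trace}. A {\bf generating array} is an array $\zeta$ defined on $\Omega$ so that $\zeta_{\bar a}$ generates $\F_{\{\bar a\}}$ and $g\zeta_{\bar a}=\zeta_{g\bar a}$ almost surely, for all $g$ and $\bar a$. To obtain one, choose a generator for one tuple in each orbit and translate it. We will prove the following form of the representation, which does not involve the Ramsey property.

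\begin{lemma}\label{L:code}
Let $\zeta$ be a generating array. There are a $G$-flow $S$, continuous maps $z\mapsto z[\bar a]$ from $S$ to a Hausdorff space, and Borel functions $f_\sigma$ indexed by the points of that space, so that:
\begin{enumerate}
\item $(gz)[g\bar a]=z[\bar a]$ for all $g\in G$, $z\in S$ and tuples $\bar a$;
\item for every $z\in S$, the array $\big(f_{z[\bar a]}(u[\bar a])\big)_{\bar a}$ has the same law as $\zeta$.
\end{enumerate}
\end{lemma}

We first deduce the results of the introduction, in which $\M$ is any admissible structure.

\begin{proof}[Proof of Theorem \ref{T:main} from Lemma \ref{L:code}]
(1) Realize the invariant array $\xi$ as the coordinate process on the flow $\Omega$ of all maps from tuples to $[0,1]$. Let $\M^*$ be a Ramsey expansion and set $G^*:=\Aut(\M^*)$. Let $K$ be as in Section \ref{SS:adm}. Since $G^*$ preserves a linear order on the finite set $K$, we have $G^*\leq G_K$.

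Apply Lemma \ref{L:code} to $G_K$ acting on $M\setminus K$, and take $z\in S$ fixed by $G^*$. Then $z[\bar a]$ depends only on the $G^*$-orbit of $\bar a$. If $\bar b$ is a tuple in $M$ and $\bar a$ results from deleting its entries in $K$, then $\xi_{\bar b}$ is fixed by $G_{K\cup\{\bar a\}}$. So it is almost surely a Borel function of $\zeta_{\bar a}$, and this function can be chosen to depend only on the $G_K$-orbit of $\bar b$. Composing it with $f_{z[\bar a]}$ represents $\xi$ over $\M^*$.

(2) We show more generally that, for every tuple $\bar c$, an array $\xi$ is $G_{\{\bar c\}}$-invariant if and only if it is representable over $(\M,\bar c)$. Representable arrays are clearly invariant. If $\M$ is Ramsey, then so is $(\M,\bar c)$, and the converse is (1).

Otherwise let $<$ be a free order with $(\M,<)$ Ramsey. By (1) applied to $(\M,\bar c)$, the array $\xi$ is representable over $(\M,<,\bar c)$. By property (b) of free orders, the function used at $\bar a$ depends only on the $G_{\{\bar c\}}$-orbit of $\bar a$ and on the relative order of the entries of $\bar c$ and $\bar a$.

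Let $<'$ be any linear order on $M$ which agrees with $<$ on $\{\bar c\}$, and let $A\supseteq\{\bar c\}$ be finite. By (a), some $g\in G$ is increasing from $(A,<')$ to $(M,<)$, and by (b) we may assume that $g$ fixes $\bar c$. So the representation makes sense with $<'$ in place of $<$, and on the tuples in $A$ it yields the law of $(\xi_{g\bar a})$, which is that of $(\xi_{\bar a})$. Thus every such $<'$ yields the law of $\xi$.

We may therefore choose $<'$ at random. Put $\{\bar c\}$ first, and order the other points according to new independent uniform variables $t_a$. Coding each pair $(t_a,u_{\{a\}})$ by a single uniform variable gives a representation over $(\M,\bar c)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:quasi}]
Each $\mu_i$ has countably many translates, and $G$ permutes them. So the combinations in the statement are quasi--invariant. Conversely, by \cite[Theorem 1.1]{Ts24}, every non-singular action of the automorphism group of an $\omega$-categorical structure is a countable disjoint union of actions induced from probability measure preserving actions of open subgroups. Hence a quasi--invariant law is equivalent to a positive convex combination of the translates of countably many laws $\mu_i$, each invariant under some $G_{\{\bar c_i\}}$. We have just shown that $\mu_i$ is representable over $(\M,\bar c_i)$.
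\end{proof}

\subsection{Skolem hulls}
Assume again that $\M$ has no algebraicity. By $\omega$-categoricity there is a finite bound $s_n$ on the number of $G_A$-orbits in $M$ for $|A|=n$. For $n\geq0$ and $i<s_n$, take an $n$-ary function symbol $h_{n,i}$. For $A\subseteq M$, let $T(A)$ be the least set of formal terms which contains $A$ and which contains $h_{n,i}(\bar t)$ whenever $\bar t$ is an $n$-tuple in $T(A)$. Then
\[T(A)\cap T(A')=T(A\cap A'),\]
and $G$ acts on the countable set $T(M)$ by substitution.

A {\bf Skolem map} is an injection $e\colon T(M)\to M$ so that:
\begin{enumerate}
\item[(i)] $e\upharpoonright M$ is an embedding;
\item[(ii)] for every $n$-tuple $\bar t$ of terms, $\{e(h_{n,i}(\bar t))\colon i<s_n\}$ meets every infinite $G_{\{e\bar t\}}$-orbit.
\end{enumerate}
By (ii), the set $e(T(A))$ is a model for every $A\subseteq M$. Skolem maps exist: by Lemma \ref{L:move}(1), start with an embedding whose range has dense complement, and then assign unused values to the remaining terms one at a time, treating subterms first.

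The {\bf type} of $e$ is the function $\bar t\mapsto\tp(e\bar t)$. Let $S_0$ be the set of types of Skolem maps, viewed inside a product of finite sets. A pointwise limit of such types is again of the form $\bar t\mapsto\tp(e\bar t)$ for an injection $e$, which can be built one term at a time. Each instance of (i) and (ii) depends on a single coordinate of the type. So $S_0$ is closed, and it is a $G$-flow under $(gs)(\bar t):=s(g^{-1}\bar t)$.

\subsection{Proof of Lemma \ref{L:code}}

\begin{proof}[Proof of Lemma \ref{L:code}]
Set $S:=S_0\times\LO(M)$. An $n$-tuple $\bar a$ identifies $T(\{\bar a\})$ with the set of terms in $n$ fixed variables. For $s\in S_0$, let $s[\bar a]$ be the restriction of $s$ to the tuples in $T(\{\bar a\})$, read through this identification. For $z=(s,<)$, let $z[\bar a]$ consist of $s[\bar a]$ and the order type of $\bar a$. These maps are continuous and satisfy (1).

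Fix $z=(s,<)$ and a Skolem map $e$ of type $s$. For finite $A$, set
\[\eta_A:=\big(\zeta_{e\bar t}\colon\bar t\text{ is a tuple in }T(A)\big).\]
This variable takes values in a standard Borel space and generates $\F_{e(T(A))}$.

\begin{claim}\label{Cl:indep}
For nonempty finite $A$, the variable $\eta_A$ is conditionally independent of $(\eta_C)_{C\not\supseteq A}$ given $(\eta_C)_{C\subsetneq A}$.
\end{claim}
\begin{proof}[Proof of Claim]
Consider the $|A|$-systems
\[\bN:=\big(e(T(A\setminus\{a\}))\big)_{a\in A}\qquad\text{and}\qquad\bN':=\big(e(T(M\setminus\{a\}))\big)_{a\in A}.\]
The variables $(\eta_C)_{C\subsetneq A}$ generate $\F_{\bN}$, and the variables $(\eta_C)_{C\not\supseteq A}$ generate $\F_{\bN'}$. The two systems have the same trace on $e(T(A))$. By Theorem \ref{T:trace}, $\E[f\mid\F_{\bN}]=\E[f\mid\F_{\bN'}]$ whenever $f$ is bounded and $\F_B$-measurable for some finite $B\subseteq e(T(A))$. Such $f$ are dense in $L^2(\F_{e(T(A))})$.
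\end{proof}

Let $\bar a$ be the increasing enumeration of $A$, and use it to index the subsets of $A$ and the coordinates of $\eta_A$. Since $\zeta$ is invariant, the joint law of $(\eta_C)_{C\subseteq A}$ then depends only on $s[\bar a]$. Every probability kernel between standard Borel spaces can be realized by a Borel function of its argument and an independent uniform variable. So for each possible value of $s[\bar a]$ we may choose, once and for all, a Borel function $\kappa_{s[\bar a]}$ which realizes the conditional law of $\eta_A$ given $(\eta_C)_{C\subsetneq A}$. Define recursively, starting with $A=\emptyset$,
\[\tilde\eta_A:=\kappa_{s[\bar a]}\big((\tilde\eta_C)_{C\subsetneq A},u_A\big).\]
List the finite subsets of $M$ so that each comes after its proper subsets. By Claim \ref{Cl:indep} and induction along this list, $(\tilde\eta_A)_A$ has the same law as $(\eta_A)_A$.

For any enumeration $\bar b$ of $A$, let $\tilde\zeta_{\bar b}$ be the coordinate of $\tilde\eta_A$ indexed by $\bar b$, viewed as a tuple of terms. Then $\tilde\zeta$ has the law of $(\zeta_{e\bar b})_{\bar b}$, which by (i) is the law of $\zeta$. Unwinding the recursion expresses $\tilde\zeta_{\bar b}$ as a Borel function of $u[\bar b]$. This function depends only on $z[\bar b]$, because $z[\bar b]$ determines $s[\bar c]$ for the increasing enumeration $\bar c$ of each subset of $A$. We take it as $f_{z[\bar b]}$.
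\end{proof}

\section{Invariant measures on the universal minimal flow are uniform}\label{S:ue}

In this section the universal minimal flow $X$ of $G$ is metrizable. By Zucker's theorem \cite{Zu}, $X$ is then the orbit closure of an $\omega$-categorical expansion $\M^*$ of $\M$, taken in the language with one relation for each $\Aut(\M^*)$-orbit of tuples. For $x\in X$ and finite $A$, let $x_A$ be the restriction of $x$ to $A$, and let $X_A$ be the finite set of all such restrictions. Two points of the dense orbit $G\cdot\M^*$ with the same restriction to $A$ lie in the same $G_A$-orbit. Consequently:
\begin{equation}\label{E:local}
\text{continuous $G_A$-invariant maps from $X$ to Hausdorff spaces depend only on $x_A$.}
\end{equation}

\begin{lemma}\label{L:uniform}
Let $\M$ be admissible with no algebraicity and let $\nu$ be an invariant probability measure on $X$. For every finite $A$, the image $\nu_A$ of $\nu$ on $X_A$ is uniform.
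\end{lemma}

In particular, for such $\M$ the group $G$ is amenable if and only if, for all finite $A\subseteq B$, the fibres of the restriction map $X_B\to X_A$ have equal size.

\begin{proof}[Proof of Theorem \ref{T:ue} from Lemma \ref{L:uniform}]
Let $K$ be as in Section \ref{SS:adm}. The subgroup $H:=G_K$ is open, normal and of finite index. Let $X'$ be its universal minimal flow. Choose an equivariant continuous map from $X$ to the induced flow $G\times_HX'$, and let $X^0\subseteq X$ be the preimage of the fibre over the trivial coset. Then $X$ is the disjoint union of the $[G:H]$ translates of $X^0$. So $X^0$ is a minimal $H$-flow. It maps to $X'$, and is therefore isomorphic to $X'$.

Lemma \ref{L:uniform}, applied to $H$ acting on $M\setminus K$, shows that $X^0$ has at most one $H$-invariant probability measure. Hence $X$ has at most one $G$-invariant probability measure, and by amenability it has exactly one. Every minimal flow is a factor of $X$, and by amenability its invariant measures lift to invariant measures on $X$; see \cite{AKL}. So $G$ is uniquely ergodic.
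\end{proof}

\subsection{Two lemmas on orders}
Assume from now on that $\M$ has no algebraicity. Let $O_1,\ldots,O_l$ be the $G$-orbits in $M$. On each orbit which has a $G$-invariant linear order, fix one. Let $Y\subseteq\LO(M)$ be the flow of all orders which extend these and satisfy $O_1<\cdots<O_l$. Let $Y_A$ be the set of their restrictions to $A$.

By the Krein--Milman theorem it is enough to prove Lemma \ref{L:uniform} for extreme invariant measures. Fix such a $\nu$, and use the notation of Section \ref{S:trace} for $(\Omega,\mu)=(X,\nu)$. Then $\F_\emptyset$ is trivial, so the $\sigma$-algebras $\F_{\{a\}}$, $a\in M$, are independent by Fact \ref{F:diss}.

\begin{lemma}\label{L:order}
Each $X_{\{a\}}$ is a singleton. If $\pi\colon X\to Y$ is continuous and equivariant, then under $\nu$ the order $\pi(x)\upharpoonright A$ is uniform on $Y_A$ and is measurable with respect to $\bigvee_{a\in A}\F_{\{a\}}$.
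\end{lemma}
\begin{proof}
Let $U$ be a fibre of $x\mapsto x_{\{a\}}$ of positive measure. The clopen set $gU$ depends only on $ga$ and belongs to $\F_{\{ga\}}$. By independence and compactness, $\bigcap_ggU$ is nonempty. By minimality it is $X$, so $U=X$.

Let $O$ be an orbit with no invariant order, and let $H$ be the closure of the image of $G$ in $\mathrm{Sym}(O)$. It is transitive, oligomorphic and has no algebraicity. For finite $A,B\subseteq O$, the group $\langle H_A,H_B\rangle$ is open, hence closed. It contains the image of $G_{A\cap B}$, which is dense in $H_{A\cap B}$. So by Lemma \ref{L:gen} we may apply Fact \ref{F:LO} to $H$, and $\pi(x)\upharpoonright O$ is the uniform random order.

For $a\in O$, let $t_a$ be the limiting frequency of the points below $a$ along an enumeration of $O$. For the uniform random order this limit exists almost surely, and any two enumerations give almost surely the same value. Moreover $t_a$ is uniform in $[0,1]$, and these variables induce the order. Thus $t_a$ is $\F_{\{a\}}$-measurable. It follows that the $t_a$ from all such orbits are jointly independent, which gives both assertions about $\pi$.
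\end{proof}

\begin{lemma}\label{L:collapse}
Let $\xi_{\bar a}=f_{\tp(\bar a)}(u[\bar a])$, where each $f_p$ has finite range. There are values $J_{\bar a}(<)$, for $<$ in $\LO(M)$, which depend only on $\tp(\bar a)$ and on the order type of $\bar a$, with the following property. For every $<$ and every finite set of tuples, with positive probability $\xi_{\bar a}=J_{\bar a}(<)$ holds for all of these tuples.
\end{lemma}
\begin{proof}
Take independent uniform variables $u'$ indexed by the finite subsets of $\mathbb Q$. Colour each $n$-tuple $\bar r$ in $\mathbb Q$ by $(f_p(u'[\bar r]))_p$, where $p$ ranges over the finitely many $G$-orbits of $n$-tuples. The support of this random colouring is an $\Aut(\mathbb Q,<)$-flow. Since $(\mathbb Q,<)$ is Ramsey, the support contains a colouring which depends only on order types. Let $J_{\bar a}(<)$ be the $\tp(\bar a)$-coordinate of the colour which it gives to the order type of $\bar a$. The required property follows by embedding $(M,<)$ into $(\mathbb Q,<)$.
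\end{proof}

\subsection{Proof of Lemma \ref{L:uniform}}

\begin{proof}[Proof of Lemma \ref{L:uniform}]
Apply Lemma \ref{L:code} to a generating array $\zeta$ on $(X,\nu)$, and let $\theta\colon X\to S$ be continuous and equivariant. For each tuple $\bar a$, with $A=\{\bar a\}$, choose a Borel map $b_{\bar a}\colon[0,1]\to X_A$ so that $x_A=b_{\bar a}(\zeta_{\bar a}(x))$ for $\nu$-almost all $x$. We may arrange that $b_{g\bar a}=g\circ b_{\bar a}$. By \eqref{E:local}, the formula
\[\phi^u_A(x_A):=b_{\bar a}\big(f_{\theta(x)[\bar a]}(u[\bar a])\big)\]
defines a random map $X_A\to X_A$. It depends only on $u[\bar a]$, and does so equivariantly. There are only countably many pairs $(A,x_A)$, so Lemma \ref{L:code}(2) gives:
\begin{enumerate}
\item[(I)] almost surely the maps $\phi^u_A$ do not depend on the enumerations $\bar a$, and commute with the restriction maps $X_B\to X_A$;
\item[(II)] for every fixed $x_A\in X_A$, the point $\phi^u_A(x_A)$ has law $\nu_A$.
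\end{enumerate}
Let $r_A$ be the least size of the image of a composition of maps, each of which occurs as $\phi^u_A$ with positive probability.

\begin{claim}\label{Cl:fibres}
There is a continuous equivariant $\pi\colon X\to Y$ so that, for every finite $A$, the fibres of the induced map $\pi_A\colon X_A\to Y_A$ have size at most $r_A$.
\end{claim}
\begin{proof}[Proof of Claim]
Let $u^1,u^2,\ldots$ be independent copies of $u$ and set
\[I_A:=\bigcap_n\phi_A^{u^1}\circ\cdots\circ\phi_A^{u^n}(X_A).\]
Almost surely, a fixed word which attains $r_A$ occurs as a block of consecutive maps in this sequence. So $|I_A|=r_A$. By (I), $I_B$ restricts into $I_A$ whenever $A\subseteq B$.

Code each sequence $(u^n_C)_n$ by one uniform variable, and use $G$ to identify the sets $X_{\{\bar a\}}$ along each orbit of tuples. Then Lemma \ref{L:collapse} applies to $(I_{\{\bar a\}})_{\bar a}$. Its values inherit every almost sure property which involves finitely many tuples. We thus obtain sets $J_A(<)\subseteq X_A$ of size $r_A$, depending only on the restriction of $<$ to $A$, so that $J_{gA}(g\cdot{<})=gJ_A(<)$ and $J_B(<)$ restricts into $J_A(<)$. By compactness,
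\[W:=\{(x,<)\in X\times Y\colon x_A\in J_A(<)\text{ for all finite }A\}\]
is nonempty, and it is closed and invariant.

By universality there is a continuous equivariant map $(\alpha,\beta)\colon X\to W$. The map $\alpha\colon X\to X$ is onto by minimality. By \eqref{E:local} it induces a surjection, hence a bijection, of each finite set $X_A$. So $\alpha$ is a homeomorphism. Set $\pi:=\beta\circ\alpha^{-1}$. The map $\pi_A$ is well defined by \eqref{E:local}, and $x_A\in J_A(\pi(x))$ for all $x$. So each fibre of $\pi_A$ is contained in a set of size $r_A$.
\end{proof}

\begin{claim}\label{Cl:image}
Almost surely, the image of $\phi^u_A$ is a fibre of $\pi_A$ and has size $r_A$.
\end{claim}
\begin{proof}[Proof of Claim]
By Lemma \ref{L:order} there is a Borel function $c$ so that $\pi_A(b_{\bar a}(\zeta_{\bar a}))=c((\zeta_a)_{a\in A})$ almost surely. By Lemma \ref{L:code}(2), for each $x$ we almost surely have
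\[\pi_A(\phi^u_A(x_A))=c\big((f_{\theta(x)[a]}(u[a]))_{a\in A}\big).\]
Since $X_{\{a\}}$ is a singleton, $\theta(x)[a]$ does not depend on $x$, by \eqref{E:local}. So the image of $\phi^u_A$ lies in a single fibre. The image has at least $r_A$ points, while the fibre has at most $r_A$ points by Claim \ref{Cl:fibres}.
\end{proof}

Let $u'$ be an independent copy of $u$. Almost surely the image of $\phi^u_A\circ\phi^{u'}_A$ has at least $r_A$ points. So, by Claim \ref{Cl:image}, $\phi^u_A$ maps the image of $\phi^{u'}_A$ bijectively onto its own image. Choose $y$ uniformly from the image of $\phi^{u'}_A$, independently of $u$. Given $u$ and $u'$, the point $\phi^u_A(y)$ is uniform on a fibre of $\pi_A$ of size $r_A$. On the other hand, its law is $\nu_A$ by (II).

Hence $\nu_A$ is a mixture of uniform measures on fibres of size $r_A$. By Lemma \ref{L:order}, every fibre has mass $1/|Y_A|$. So every fibre occurs in the mixture, and every point of $X_A$ has mass $1/(r_A|Y_A|)$.
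\end{proof}

\section{Examples}\label{S:ex}

In the first two examples Theorem \ref{T:main} classifies all invariant arrays.

\begin{example}[Free amalgamation]
Let $\M$ be the limit of a free amalgamation class in a finite relational language. It has no algebraicity, it has weak elimination of imaginaries \cite{Con}, and it is order--Ramsey \cite{NR,KPT}. So its invariant arrays are exactly those representable over $\M$. For instance, an invariant random binary relation on a Henson graph is given by two Borel functions of $(u_\emptyset,u_{\{a\}},u_{\{b\}},u_{\{a,b\}})$, one used on edges and the other on non-edges.

If $\M$ is a $(k+1)$-uniform hypergraph, then there is a single orbit of $n$-tuples for each $n\leq k$. Hence every invariant random expansion of arity at most $k$ is exchangeable. This was proved in \cite{BJM} under additional assumptions on the class, such as finite boundedness when $k=2$.
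\end{example}

\begin{example}[The rational order]
The structure $(\mathbb Q,<)$ is admissible and Ramsey. Here Theorem \ref{T:main} recovers Kallenberg's representation of contractable arrays \cite{Kal}.
\end{example}

The remaining examples are well known. They show the role of the hypotheses.

\begin{example}[The generic two-graph]
Let $\Gamma$ be the random graph, and let $\M$ be its reduct to the set of triples which span an odd number of edges. The group $G$ is $2$-transitive, and each point stabilizer acts on the other points as the automorphism group of a random graph. So $\langle G_A,G_B\rangle=G_{A\cap B}$ when $A\cap B\neq\emptyset$. If $A,B$ are disjoint and nonempty, pick $a\in A$ and $g\in G_{B\cup\{a\}}$ with $A\cap gA=\{a\}$. Then $\langle G_A,G_B\rangle$ properly contains the maximal subgroup $G_{\{a\}}$, so it is $G$. By Lemma \ref{L:gen}, $\M$ is admissible.

Toss a fair coin at each vertex, and exchange edges and non-edges of $\Gamma$ between vertices with different outcomes. This random graph is invariant under $G$. It determines $\M$, so it is not exchangeable, and by $2$-transitivity it is not representable over $\M$. Thus the passage to an expansion in Theorem \ref{T:main}(1) cannot be omitted.
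\end{example}

\begin{example}[High algebraicity and imaginaries]
The countably infinite vector space over $\mathbb F_2$ has weak elimination of imaginaries but is highly algebraic. On it, let $\xi$ be a Haar random linear functional. An equivalence relation with infinitely many infinite classes has no algebraicity but fails weak elimination of imaginaries. On it, let $\xi$ be constant on classes, with an independent fair coin for each class.

Both structures have $\omega$-categorical Ramsey expansions $\M^*$; see \cite{KPT}. In a representation over $\M^*$, the variables $\xi_a$ would be conditionally independent given $u_\emptyset$. Since each of them is determined by the others, each would be a function of $u_\emptyset$. Then $\xi$ would almost surely be constant on each of the finitely many orbits of $\Aut(\M^*)$, which is false. So neither of these two hypotheses can be dropped from Theorem \ref{T:main}(1).
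\end{example}

\end{document}
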